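\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Gal}{Gal}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\A}{\mathbb A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\fD}{\mathfrak D}
\newcommand{\st}{\mathrm{st}}
\newcommand{\scn}{\mathrm{sc}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\der}{\mathrm{der}}
\newcommand{\disc}{\mathrm{disc}}
\newcommand{\bS}{\mathbf S}

\title[Invariance of $R$-groups for reductive groups]{Invariance of $R$-groups between inner forms of arbitrary $p$-adic reductive groups}
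\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compare induction from discrete series on the inner forms of an arbitrary connected reductive $p$-adic group. Without using a local Langlands correspondence, we group the discrete series into stable packets and prove that the Plancherel measure is constant on each packet. A packet therefore has an $R$-group, independent of the inner form, in which the Knapp--Stein $R$-groups of its members are the stabilizers. As applications, we identify the Knapp--Stein and Arthur $R$-groups for all inner forms of symplectic and special orthogonal groups, and for all Levi subgroups of type $A$ in inner forms of split groups, exceptional groups included.
\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the reducibility of representations induced from discrete series, and how it changes when a reductive $p$-adic group is replaced by an inner form. Choiy and Goldberg \cite[Theorem 3.6]{CG} treated the inner forms of $SO_{2n+1}$, $Sp_{2n}$, $SO_{2n}$ and $SO^*_{2n}$. For discrete series $\sigma,\sigma'$ of corresponding Levi subgroups with a common parameter $\phi$, they obtained isomorphisms
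\begin{equation}\label{eq:CG}
R_\sigma\simeq R_{\phi,\sigma}\simeq R_\phi\simeq R_{\phi,\sigma'}\simeq R_{\sigma'}
\end{equation}
among the Knapp--Stein, Arthur and endoscopic $R$-groups. They assumed the stabilization of the twisted trace formula and an endoscopic classification for the inner forms. The first is now supplied by \cite{MW16} and the recent preprint \cite{HD}. Classifications exist for the special orthogonal groups of quadratic spaces \cite{CZ,Ish}, but we know of none for the quaternionic groups of arbitrary rank. For other groups \eqref{eq:CG} can fail, as Chao and Li showed for $SL_n$ \cite{CL}. Here we prove the form of the invariance which holds for every connected reductive group, and we assume no classification.

Let $M^*$ be a Levi subgroup of a quasi-split group $G^*$ over a $p$-adic field of characteristic zero. Call two discrete series of inner forms of $M^*$ \emph{linked} if the stable averages of their elliptic characters are not orthogonal. Linking generates an equivalence relation, whose classes we call \emph{stable packets}. An $L$-packet with the expected stability properties lies in one stable packet (Lemma \ref{lm:packets}). Our main result, Theorem \ref{thm:main}, is that all members of a stable packet $\Pi$ have the same Plancherel measure. It follows that there is a group $R_\Pi$, common to all the inner forms, with
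\[
R_\sigma=\{r\in R_\Pi:{}^r\sigma\simeq\sigma\}\qquad\text{for every }\sigma\in\Pi .
\]

Shahidi \cite[\S9]{Sha} derived the constancy of Plancherel measures on $L$-packets from the conjectural stability of the packets. Varma \cite{Var} developed this argument, including the passage to inner forms, for sets of representations assumed to behave as $L$-packets with respect to stable characters. These are the closest general results that we know. Mui\'c and Savin \cite{MS} and Choiy \cite{Cho} transferred Plancherel measures for Levi subgroups built from general linear groups. From them we take the idea of comparing global functional equations, and of repeating the given local group at several places. Their arguments use a global Jacquet--Langlands correspondence, which is not available in general. We use a simple trace formula with a stabilizing test function, in the manner of Kottwitz \cite{Kot88}. This leaves the representations at the auxiliary places uncontrolled. The new step is to grade orbital integrals by Plancherel measures, so that they take values in the group ring of a torsion-free abelian group. That ring is a domain, and the auxiliary places cancel. The proof uses no fundamental lemma.

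Arthur \cite{Art89} conjectured that $R_\sigma\simeq R_{\phi,\sigma}$ in general. We prove this for two families in which parameters are available. Theorem \ref{thm:classical} gives \eqref{eq:CG} for all the groups of \cite{CG}, with no hypothesis on the inner forms. Theorem \ref{thm:typeA} treats every Levi subgroup of type $A$ in every inner form of a split group. For this we prove, by potential automorphy, that the Plancherel measure has the zeros and poles predicted by Langlands. This includes the exterior cubes and triple products occurring in $E_6$, $E_7$ and $E_8$. Earlier results of this kind cover exterior and symmetric squares \cite{Hen10}, and generic representations of classical groups, general spin groups and $G_2$ (see \cite{HSX}). For the exterior cube of $GL_6$, stability of $\gamma$-factors was recently proved in \cite{DS}. We do not attach a parameter to a general stable packet, nor do we prove that stable packets are finite in general. In particular we do not prove Arthur's conjecture outside these two families.

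Section \ref{sec:pre} fixes notation and recalls the harmonic analysis we need. Section \ref{sec:transfer} defines stable packets and proves the main theorem. Section \ref{sec:arthur} contains the applications to Arthur $R$-groups. Two global lemmas are proved in Appendix \ref{sec:app}.

\section{Preliminaries}\label{sec:pre}

\subsection{Basic notation}
Let $F$ be a finite extension of $\QQ_p$ and $G$ a connected reductive $F$-group. Let $P=MN$ be an $F$-parabolic subgroup, with opposite $\bar P=M\bar N$. We write $A=A_M$ for the split component of $M$, $W_M=N_G(A)/M$ for the Weyl group, and $\Phi(P,A)$ for the set of reduced roots of $A$ in $N$. For $\alpha\in\Phi(P,A)$, let $M_\alpha$ be the centralizer of $(\ker\alpha)^\circ$. If $T$ is a maximal torus of $M$, then $T_\scn$ is its inverse image in the simply connected cover $M_\scn$ of $M_\der$.

The set of unitary discrete series of $M(F)$ is $\Pi_\disc(M)$, and $i_{G,M}$ is normalized induction. For an irreducible representation $\pi$ of $M(F)$, we write $\Theta_\pi$ for its character and $\pi_\lambda$ for its unramified twist by $\lambda\in\mathfrak a^*_\CC=X^*(M)_F\otimes\CC$.

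\subsection{Inner forms and Plancherel measures}\label{sec:inner}
Fix a quasi-split group $G^*$ with a parabolic subgroup $P^*=M^*N^*$, and put $\bar M=M^*/Z(G^*)$. An \emph{inner form} $(G,M)$ of $(G^*,M^*)$ is its twist by a cocycle with values in $\bar M$. We fix one cocycle in each class of $H^1(F,\bar M)$. Every pair consisting of a connected reductive $F$-group and a Levi subgroup arises in this way. The twisting identifies $A$, $\mathfrak a_\CC^*$, $\Phi(P,A)$ and the geometric conjugacy classes of $M$ with the corresponding objects for $M^*$.

Choose a nonzero invariant $F$-rational form of top degree on $N^*\times\bar N^*$. It is fixed by $\bar M$, so it defines an $F$-rational form on $N\times\bar N$ for each inner form. We use the resulting Haar measures, and we do the same in each $M_\alpha$. For irreducible $\pi$, the Plancherel measure is defined in terms of the standard intertwining operators by
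\[
J_{P|\bar P}(\pi_\lambda)\,J_{\bar P|P}(\pi_\lambda)=\mu(\pi_\lambda)^{-1}.
\]
Replacing $G$ by $M_\alpha$ gives $\mu_\alpha(\pi_\lambda)$. We recall three facts from \cite[IV.3, V.2]{Wal}.
\begin{enumerate}[(P1)]
\item The function $\mu(\pi_\lambda)$ is nonzero, and is rational in the unramified character defined by $\lambda$.
\item If $\pi$ is a subquotient of $i_{M,M_0}(\rho)$ with $\rho$ supercuspidal, then $\mu(\pi_\lambda)=\prod_\beta\mu_\beta(\rho_\lambda)$ for compatible measures, where $\beta$ runs over the reduced roots of $A_{M_0}$ in $N$. In particular $\mu(\pi_\lambda)$ depends only on the cuspidal support of $\pi$.
\item If $\pi\in\Pi_\disc(M)$, then $\mu(\pi_\lambda)$ is holomorphic and nonnegative for imaginary $\lambda$.
\end{enumerate}

\subsection{$R$-groups}
For $\sigma\in\Pi_\disc(M)$, let $W(\sigma)$ be its stabilizer in $W_M$, and put
\[
\Delta'_\sigma=\{\alpha\in\Phi(P,A):\mu_\alpha(\sigma)=0\},\qquad
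R_\sigma=\{w\in W(\sigma):w\Delta'_\sigma=\Delta'_\sigma\}.
\]

\begin{thm}[Harish-Chandra, Knapp--Stein, Silberger \cite{Sil}]\label{thm:KS}
The set $\pm\Delta'_\sigma$ is a root system, and its Weyl group $W'_\sigma$ lies in $W(\sigma)$. One has $W(\sigma)=R_\sigma\ltimes W'_\sigma$ and $\dim\End_{G(F)}(i_{G,M}(\sigma))=|R_\sigma|$.
\end{thm}

Let $\phi:W_F\times SL_2(\CC)\to{}^LM$ be an elliptic tempered parameter, with centralizer $C_\phi$ in $\widehat G$. Then $A_{\widehat M}=(Z(\widehat M)^{\Gal(\bar F/F)})^\circ$ is a maximal torus of $C_\phi^\circ$. Let $W_\phi$ and $W^\circ_\phi$ be its Weyl groups in $C_\phi$ and $C^\circ_\phi$. The group $W_\phi$ is identified with the stabilizer in $W_M$ of the $\widehat M$-conjugacy class of $\phi$. The endoscopic and Arthur $R$-groups \cite[\S7]{Art89} are
\[
R_\phi=W_\phi/W_\phi^\circ,\qquad R_{\phi,\sigma}=(W_\phi\cap W(\sigma))/(W^\circ_\phi\cap W(\sigma)).
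\]

\subsection{Elliptic characters}\label{sec:ell}
We call $\delta\in M$ \emph{regular} if the centralizer of its image in $M/A$ is a maximal torus $T/A$. A regular $\delta\in M(F)$ is \emph{elliptic} if $T/A$ is anisotropic. Since $H^1(F,M_\scn)=1$, the conjugacy classes in the stable class of a regular $\delta$ are parametrized by the finite group
\begin{equation}\label{eq:D}
\fD(F,T)=\operatorname{im}\bigl(H^1(F,T_\scn)\to H^1(F,T)\bigr).
\end{equation}
Elliptic tori transfer to all inner forms \cite[\S10]{Kot86}. So the set $\cE$ of elliptic stable classes, and the number of conjugacy classes in each of them, are independent of the inner form.

Fix a unitary character $\omega$ of $A(F)$. \emph{Test functions} on $M(F)$ are locally constant, compactly supported modulo $A(F)$, and transform under $A(F)$ by $\omega^{-1}$. A test function $f$ is \emph{cuspidal} if its orbital integrals vanish at the regular non-elliptic elements. For elliptic $\delta$ and for $\gamma\in\cE$, put
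\[
O(f)(\delta)=\int_{M(F)/A(F)}f(g\delta g^{-1})\,dg,\qquad S_\gamma(f)=\sum_{\delta}O(f)(\delta),
\]
the sum being over the conjugacy classes in $\gamma$. Any locally constant $\omega^{-1}$-equivariant function on the space of elliptic classes, compactly supported modulo $A(F)$, equals $O(f)$ for some $f$ supported on the elliptic set. Let $\cL(M)$ be the completion of the space of these functions for the inner product
\[
\langle\varphi,\varphi'\rangle=\sum_T|W(M(F),T)|^{-1}\int_{T(F)/A(F)}|D^M(t)|\,\varphi(t)\overline{\varphi'(t)}\,dt .
\]
Here $T$ runs over the elliptic maximal tori up to conjugacy, $D^M$ is the Weyl discriminant, and $T(F)/A(F)$ has volume one.

The functions constant on stable classes form a closed subspace $\cL^\st$ of $\cL(M)$. As a Hilbert space of functions on $\cE$, it is the same for all inner forms. We write $\varphi\mapsto\varphi^\st$ for the orthogonal projection onto $\cL^\st$, which averages over each stable class.

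If $A(F)$ acts on an irreducible $\pi$ by $\omega$, let $\theta_\pi\in\cL(M)$ be the restriction of $\overline{\Theta}_\pi$ to the elliptic set. We use the following results.
\begin{enumerate}[(E1)]
\item For cuspidal $f$ one has $\tr\pi(f)=\langle O(f),\theta_\pi\rangle$. The functions $O(f)$, with $f$ cuspidal, are exactly the finite linear combinations of the $\theta_\pi$ (\cite{Kaz}, \cite[\S5]{Art93}).
\item If $\pi$ and $\pi'$ have different cuspidal supports, then $\langle\theta_\pi,\theta_{\pi'}\rangle=0$. The $\theta_\sigma$ with $\sigma\in\Pi_\disc(M)$ are orthonormal. (See \cite[\S6]{Art93}; the Langlands classification reduces the first statement to tempered representations.)
\item If test functions $f_1,f_2$ on two inner forms satisfy $S_\gamma(f_1)=S_\gamma(f_2)$ for all $\gamma\in\cE$, and $f_1(1)\ne0$, then $f_2(1)\ne0$. Indeed, on an elliptic torus the term of degree zero in the Shalika germ expansion of $S_\gamma(f)$ is a nonzero constant times $f(1)$ \cite{Rog}.
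\end{enumerate}

\section{Transfer of $R$-groups}\label{sec:transfer}

\subsection{Stable packets}
The following definition is modelled on M{\oe}glin's use of stable projections for quasi-split classical groups \cite{Moe}.

\begin{df}
Let $(G_1,M_1)$ and $(G_2,M_2)$ be inner forms of $(G^*,M^*)$, possibly equal. Representations $\sigma_i\in\Pi_\disc(M_i)$ are \emph{linked} if $A(F)$ acts on them by the same character and $\langle\theta_{\sigma_1}^\st,\theta_{\sigma_2}^\st\rangle\neq0$. A \emph{stable packet} is a class for the equivalence relation which linking generates on the disjoint union of the sets $\Pi_\disc(M)$.
\end{df}

The next lemma relates stable packets to $L$-packets. It is not used in the proof of the main theorem.

\begin{lm}\label{lm:packets}
\begin{enumerate}[(a)]
\item Every stable packet has a member on every inner form.
\item Suppose that a finite set $X\subset\Pi_\disc(M^*)$ supports a nonzero stable combination of characters, and that no proper subset does. Then $X$ lies in one stable packet.
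\item Let $\sum a_\sigma\Theta_\sigma$ be a finite stable combination of discrete series characters of $M^*$. Suppose that a finite combination $\sum b_\tau\Theta_\tau$ of discrete series characters of $M$ agrees with it on corresponding elliptic elements. Then each $\tau$ with $b_\tau\ne0$ is linked to some $\sigma$ with $a_\sigma\ne0$.
\end{enumerate}
\end{lm}

\begin{proof}
We use two results of \cite{Art96}, whose hypotheses are now theorems of Waldspurger and Ng\^o. First, for $f_1$ cuspidal on $M_1$ there is a cuspidal $f_2$ on $M_2$ with $O(f_2)=O(f_1)^\st$ (Proposition 3.5 there). Second, a combination of discrete series characters of $M^*$ is stable if it is stable on the elliptic set (Theorem 6.1 there).

(a) We adapt an argument of Waldspurger given in \cite{Moe}. Let $\sigma_1\in\Pi_\disc(M_1)$. Choose a cuspidal $f_1$ with $O(f_1)=\theta_{\sigma_1}$, and choose $f_2$ as above. For cuspidal $f$, the Plancherel formula reads $f(1)=\sum_\sigma d(\sigma)\tr\sigma(f)$, where $\sigma$ runs over the discrete series and $d(\sigma)$ is the formal degree. Thus $f_1(1)\ne0$, and $f_2(1)\ne0$ by (E3). Hence $\langle\theta_{\sigma_1}^\st,\theta^\st_{\sigma_2}\rangle=\tr\sigma_2(f_2)\ne0$ for some $\sigma_2\in\Pi_\disc(M_2)$.

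In (b) and (c) we may separate the characters of $A(F)$ and assume that only one occurs.

(b) Let $\theta\in\cL^\st$ be the complex conjugate of the given combination, and let $\theta'$ be the part of it belonging to one stable packet. Then
\[
\|\theta'^{\,\st}\|^2=\langle\theta'^{\,\st},\theta^\st\rangle=\langle\theta',\theta\rangle=\|\theta'\|^2 .
\]
So $\theta'\in\cL^\st$, and minimality forces $\theta'=0$ or $\theta'=\theta$.

(c) We have $\sum\bar b_\tau\theta_\tau=\sum\bar a_\sigma\theta_\sigma^\st$ in $\cL^\st$. Pairing with $\theta_\tau$ gives $\bar b_\tau=\sum\bar a_\sigma\langle\theta^\st_\sigma,\theta^\st_\tau\rangle$.
\end{proof}

\subsection{Weyl group actions}
The twisting identifies $W_M$ with $W_{M^*}$. Each element of $W_M$ has a representative in $G(F)$, because geometrically conjugate $F$-parabolic subgroups are rationally conjugate, as are the Levi components of one of them. The action of $W_M$ on $\cE$ is independent of the inner form, and it preserves the inner products. Therefore $\sigma_1$ and $\sigma_2$ are linked if and only if ${}^w\sigma_1$ and ${}^w\sigma_2$ are. So $W_M$ permutes the stable packets. We write $W(\Pi)$ for the stabilizer of a stable packet $\Pi$. Then
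\begin{equation}\label{eq:stab}
W(\sigma)\subset W(\Pi)\qquad(\sigma\in\Pi).
\end{equation}

\subsection{Main theorem}

\begin{thm}\label{thm:main}
Let $G^*$ be any connected quasi-split reductive group over $F$, let $M^*$ be any Levi subgroup, and let $\Pi$ be a stable packet.
\begin{enumerate}[(a)]
\item The functions $\mu(\sigma_\lambda)$ and $\mu_\alpha(\sigma_\lambda)$ of $\lambda$ are the same for all $\sigma\in\Pi$, on all inner forms. In particular $\Delta'_\Pi=\Delta'_\sigma$ and $W'_\Pi=W'_\sigma$ do not depend on $\sigma\in\Pi$.
\item Put $R_\Pi=\{w\in W(\Pi):w\Delta'_\Pi=\Delta'_\Pi\}$. Then $W(\Pi)=R_\Pi\ltimes W'_\Pi$, and
\[
R_\sigma=\{r\in R_\Pi:{}^r\sigma\simeq\sigma\}\qquad\text{for every }\sigma\in\Pi.
\]
\end{enumerate}
\end{thm}

\begin{rem}
One cannot replace (b) by the equality $R_\sigma=R_\Pi$. For $SL_n$ the stable packets are the usual $L$-packets (Lemma \ref{lm:typeA}), and the examples of \cite{CL} have $R_\sigma\ne R_\Pi$.
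\end{rem}

Together with Theorem \ref{thm:KS}, this gives the following.

\begin{cor}
Let $\sigma,\sigma'\in\Pi$. Then $R_\sigma=R_{\sigma'}$ if and only if $W(\sigma)=W(\sigma')$. On every inner form,
\[
\dim\End_{G(F)}(i_{G,M}(\sigma))\cdot\#\{{}^w\sigma:w\in W(\Pi)\}=|R_\Pi| .
\]
\end{cor}

We turn to the proof of Theorem \ref{thm:main}. Fix inner forms $(G_1,M_1)$ and $(G_2,M_2)$. Until the last step we assume that $\omega$ has finite order.

Let $\Lambda$ be the multiplicative group of nonzero meromorphic functions on $\mathfrak a^*_\CC$, modulo roots of unity. It is a torsion-free abelian group, so \emph{the group ring $\CC[\Lambda]$ is an integral domain}. For irreducible $\pi$, let $[\pi]\in\Lambda$ be the class of $\lambda\mapsto\mu(\pi_\lambda)$.

For $m\in\Lambda$, let $e_m$ be the orthogonal projection of $\cL(M)$ onto the closed span of the $\theta_\pi$ with $[\pi]=m$. These spans are mutually orthogonal by (P2) and (E2). If $f$ is cuspidal, then (E1) provides cuspidal functions $f^{m}$, almost all zero, with $O(f^m)=e_mO(f)$. They satisfy
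\begin{equation}\label{eq:fm}
\tr\pi(f^m)=\begin{cases}\tr\pi(f)&\text{if }[\pi]=m,\\0&\text{otherwise.}\end{cases}
\end{equation}
If $f$ is a matrix coefficient of a supercuspidal representation, only one $m$ occurs, and for it we take $f^m=f$. Define
\[
\bS_\gamma(f)=\sum_{m\in\Lambda}S_\gamma(f^m)\cdot m\in\CC[\Lambda]\qquad(\gamma\in\cE).
\]
The augmentation $\CC[\Lambda]\to\CC$ sends $\bS_\gamma(f)$ to $S_\gamma(f)$. We shall compare these graded orbital integrals on $M_1$ and $M_2$. The next two lemmas are proved in Appendix \ref{sec:app}.

\begin{lm}\label{lm:global}
Let $h=|H^1(F,\bar M)|$. There exist a totally imaginary number field $k$, a quasi-split pair $(\dot G^*,\dot M^*)$ over $k$ with inner forms $(\dot G_i,\dot M_i)$, $i=1,2$, a set $V_0$ of $h$ places, and three further places $v_1,v_2,v_3$, with these properties.
\begin{enumerate}[(a)]
\item At each of these $h+3$ places the completion is $F$, the pair $(\dot G^*,\dot M^*)$ becomes $(G^*,M^*)$, and the split component $\dot A$ of $\dot M^*$ becomes $A$.
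\item The cocycle defining $(\dot G_i,\dot M_i)$ has the class of $(G_i,M_i)$ at the places of $V_0$, and the trivial class at all other places.
\item The group $\dot M^*(k)$ is dense in the product of the $\dot M^*(k_x)$ over these $h+3$ places.
\end{enumerate}
\end{lm}

Write $\A$ for the adeles of $k$, and put $V=V_0\cup\{v_1,v_2\}$. By (b) and Lang's theorem, we may identify the adelic points outside $V_0$ of the three pairs, together with their parabolic subgroups. We use the same Haar measures there. Stably conjugate tori are given corresponding measures, and $S_\gamma$ denotes the stable orbital integral at any place.

Fix a supercuspidal representation $\rho$ of $M^*(F)$ on which $A(F)$ acts by a character of finite order; one exists by \cite{BP}. Characters of finite order at finitely many places extend to an idele class character of finite order \cite[Ch.~X]{AT}. So there is a character $\dot\omega$ of $\dot A(k)\backslash\dot A(\A)$ of finite order which equals $\omega$ at the places of $V_0$, and equals the character of $\rho$ at $v_2$. Test functions at a place $x$ are now taken with respect to $\dot\omega_x$. Put
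\[
I_i(f)=\sum_\pi\operatorname{mult}_i(\pi)\tr\pi(f),
\]
the absolutely convergent trace of $f$ on the cuspidal spectrum of $\dot M_i$ with character $\dot\omega$. We call a local test function $f$ \emph{stabilizing} if it is supported on the elliptic set and $O(f)\in\cL^\st$.

\begin{lm}\label{lm:trace}
Let $y\in\{v_1,v_3\}$, and let $f=\otimes f_x$ be a test function on $\dot M_i(\A)$. Suppose that $f_x$ is cuspidal for $x\in V_0$, that $f_{v_2}$ is a matrix coefficient of $\rho^\vee$, and that $f_y$ is stabilizing. Then
\[
I_i(f)=\sum_\gamma c_y(\gamma)\prod_xS_\gamma(f_x).
\]
Here $\gamma$ runs over the regular stable classes in $\dot M^*(k)$, modulo $\dot A(k)$, which are elliptic at $V_0\cup\{y\}$. Only finitely many terms are nonzero. The constants $c_y(\gamma)$ are positive and independent of $i$ and $f$.
\end{lm}

\begin{lm}\label{lm:FE}
Let $\pi$ be a cuspidal automorphic representation of $\dot M_1(\A)$ or $\dot M_2(\A)$. Then $\prod_{v\in V}[\pi_v]\in\Lambda$ depends only on the representation $\pi^V$ of $\dot M^*(\A^V)$.
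\end{lm}

\begin{proof}
Choose a $k$-rational invariant form of top degree on the product of the two opposite unipotent radicals in $\dot G^*$. As in Section \ref{sec:inner}, it transports to $\dot G_i$, where it gives the Tamagawa measure. The identifications outside $V_0$ preserve it. At the places of $V$ it gives our local measures, up to a positive constant $C$ independent of $i$.

The global intertwining operators $\mathcal M_{\bar P|P}(\pi_\lambda)$ and $\mathcal M_{P|\bar P}(\pi_\lambda)$ are meromorphic in $\lambda$ and inverse to each other \cite[IV.1]{MW95}. In its domain of convergence, each of them factors as $J_V\otimes J^V$. Since $J_V$ is meromorphic and generically invertible, $J^V$ continues meromorphically. It is defined in terms of $\pi^V$ alone. The functional equation gives
\[
J^V_{P|\bar P}(\pi^V_\lambda)\,J^V_{\bar P|P}(\pi^V_\lambda)=C^{-1}\prod_{v\in V}\mu(\pi_{v,\lambda}),
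\]
and the lemma follows.
\end{proof}

We say that cuspidal functions $f_1$ on $M_1(F)$ and $f_2$ on $M_2(F)$ \emph{match} if $S_\gamma(f_1)=S_\gamma(f_2)$ for all $\gamma\in\cE$.

\begin{pro}\label{pro:graded}
If $f_1$ and $f_2$ match, then $\bS_\gamma(f_1)=\bS_\gamma(f_2)$ for all $\gamma\in\cE$.
\end{pro}

\begin{proof}
For each $v\in V_0$ take any matching pair $f_{1,v},f_{2,v}$. At $v_1$ take a stabilizing function $f_{1,v_1}=f_{2,v_1}$ with a nonzero orbital integral. At $v_2$ take a matrix coefficient $f_{1,v_2}=f_{2,v_2}$ of $\rho^\vee$ which is nonzero at the identity. Put $H_i=\otimes_{v\in V}f_{i,v}$. For $m\in\Lambda$, put
\[
H_i^m=\sum_{\prod_vm_v=m}\ \bigotimes_{v\in V}f_{i,v}^{m_v},
\]
which is a finite sum.

\emph{Step 1: the spectral side.} By Lemma \ref{lm:trace} with $y=v_1$, we have $I_1(H_1\otimes f^V)=I_2(H_2\otimes f^V)$ for every test function $f^V$ on $\dot M^*(\A^V)$. Characters of inequivalent irreducible unitary representations are linearly independent, even for absolutely convergent infinite sums \cite[Lemma 6.1]{LL}. Hence, for each $\pi^V$, the number
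\[
a(\pi^V)=\sum_{\pi_V}\operatorname{mult}_i(\pi_V\otimes\pi^V)\tr\pi_V(H_i)
\]
is independent of $i$. By Lemma \ref{lm:FE}, all $\pi_V$ occurring here, for either $i$, have the same class $m(\pi^V)=\prod_{v\in V}[\pi_v]$. So \eqref{eq:fm} gives
\[
I_i(H_i^m\otimes f^V)=\sum_{\pi^V:\,m(\pi^V)=m}a(\pi^V)\tr\pi^V(f^V),
\]
which is independent of $i$.

\emph{Step 2: the geometric side.} Let $\gamma_0\in\dot M^*(k)$ be regular, and elliptic at $V\cup\{v_3\}$. Choose $f^V=\otimes f_x$ with $f_{v_3}$ stabilizing and $S_{\gamma_0}(f^V)\ne0$. Step 1 and Lemma \ref{lm:trace}, now with $y=v_3$, give
\[
\sum_\gamma c_{v_3}(\gamma)\bigl(S_\gamma(H_1^m)-S_\gamma(H_2^m)\bigr)S_\gamma(f^V)=0 .
\]
The finitely many classes which contribute are geometrically distinct in $\dot M^*/\dot A$, so they remain distinct at $v_3$. Multiply $f_{v_3}$ by the characteristic function of an open and closed $A(F)$-invariant union of stable classes which contains $\gamma_0$ and none of the others. The function is still stabilizing, and only the term of $\gamma_0$ survives. Thus $S_{\gamma_0}(H^m_1)=S_{\gamma_0}(H_2^m)$ for every $m$.

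The number $S_{\gamma_0}(H^m_i)$ is the coefficient of $m$ in $\prod_{v\in V}\bS_{\gamma_0}(f_{i,v})$. Orbital integrals are locally constant on the regular set. Lemma \ref{lm:global}(c) therefore yields
\begin{equation}\label{eq:product}
\prod_{v\in V}\bS_{\gamma_v}(f_{1,v})=\prod_{v\in V}\bS_{\gamma_v}(f_{2,v})\qquad\text{for all }(\gamma_v)\in\cE^V .
\end{equation}

\emph{Step 3: cancellation.} The factors at $v_1$ and $v_2$ are the same on both sides of \eqref{eq:product}. For suitable $\gamma_{v_1}$ and $\gamma_{v_2}$ they have nonzero augmentation; at $v_2$ this follows from (E3). Since $\CC[\Lambda]$ is a domain, we may cancel them. So \eqref{eq:product} holds with $V_0$ in place of $V$.

Fix $\gamma'\in\cE$ and a matching pair $g_1,g_2$ with $S_{\gamma'}(g_i)=1$. Using these at every place of $V_0$ gives $\bS_{\gamma'}(g_1)^h=\bS_{\gamma'}(g_2)^h$. As $\CC[\Lambda]$ is a domain containing $\CC$, the two elements differ by a root of unity. Both have augmentation $1$, so they are equal and nonzero. Finally use $f_1,f_2,\gamma$ at one place of $V_0$ and $g_1,g_2,\gamma'$ at the others, and cancel again.
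\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
(a) It is enough to treat linked $\sigma_1\in\Pi_\disc(M_1)$ and $\sigma_2\in\Pi_\disc(M_2)$. Twisting both by the same unitary unramified character preserves linking and translates both Plancherel measures. So we may assume that $\omega$ has finite order.

For $\varphi_1\in\cL(M_1)$, let $\varphi_2$ be $\varphi_1^\st$, regarded as an element of $\cL(M_2)$. We claim that
\begin{equation}\label{eq:L2}
(e_m\varphi_1)^\st=(e_m\varphi_2)^\st\qquad(m\in\Lambda).
\end{equation}
If $\varphi_1$ is locally constant and compactly supported modulo $A(F)$ on the elliptic classes, then so is $\varphi_2$. In that case $\varphi_i=O(f_i)$ for a matching pair $f_1,f_2$, and \eqref{eq:L2} is Proposition \ref{pro:graded}. The general case follows by continuity.

Suppose that $m=[\sigma_2]$ differs from $[\sigma_1]$, and take $\varphi_1=\theta_{\sigma_1}$. Then $e_m\varphi_1=0$, so $(e_m\varphi_2)^\st=0$. Since $\varphi_2\in\cL^\st$, we get $\|e_m\varphi_2\|^2=\langle e_m\varphi_2,\varphi_2\rangle=0$. Hence
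\[
\langle\theta_{\sigma_1}^\st,\theta_{\sigma_2}^\st\rangle=\langle\varphi_2,\theta_{\sigma_2}\rangle=\langle e_m\varphi_2,\theta_{\sigma_2}\rangle=0,
\]
a contradiction. So $\mu(\sigma_{1,\lambda})/\mu(\sigma_{2,\lambda})$ is a root of unity, and it equals $1$ by (P3). Linking does not involve $G^*$, so we may replace $G^*$ by $M^*_\alpha$ to obtain the same result for $\mu_\alpha$.

(b) Let $w\in W(\Pi)$ and $\sigma\in\Pi$. Transport of structure and (a) give $w(\pm\Delta'_\Pi)=\pm\Delta'_{{}^w\sigma}=\pm\Delta'_\Pi$. By Theorem \ref{thm:KS} and \eqref{eq:stab}, we have $W'_\Pi\subset W(\sigma)\subset W(\Pi)$. The group $W'_\Pi$ acts simply transitively on the positive systems of $\pm\Delta'_\Pi$, so $W(\Pi)=R_\Pi\ltimes W'_\Pi$. Finally $R_\sigma=R_\Pi\cap W(\sigma)$, because $\Delta'_\sigma=\Delta'_\Pi$.
\end{proof}

\section{Arthur $R$-groups}\label{sec:arthur}

\subsection{Langlands' formula}
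Let $r_\alpha$ be the adjoint representation of ${}^LM$ on the Lie algebra of the unipotent radical dual to $N\cap M_\alpha$. Let $\gamma(s,\cdot)$ be the Artin $\gamma$-factor, and let $\nu_a$ be the irreducible representation of $SL_2(\CC)$ of dimension $a$. We say that $(\sigma,\phi)$ \emph{satisfies Langlands' formula} if, for every $\alpha$, the quotient
\begin{equation}\label{eq:Langlands}
\frac{\mu_\alpha(\sigma_\lambda)}{\gamma(0,r_\alpha\circ\phi_\lambda)\,\gamma(0,r_\alpha^\vee\circ\phi_\lambda)}
\end{equation}
has no zeros or poles in $\lambda$. By Theorem \ref{thm:main}, this property depends only on $\phi$ and on the stable packet of $\sigma$. The following consequence is standard.

\begin{lm}\label{lm:criterion}
Let $\sigma\in\Pi_\disc(M)$ and let $\phi$ be elliptic and tempered. If $(\sigma,\phi)$ satisfies Langlands' formula, then $W'_\sigma=W^\circ_\phi$. If in addition $W(\sigma)\subset W_\phi$, then $R_\sigma\simeq R_{\phi,\sigma}$.
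\end{lm}

\begin{proof}
For a tempered representation $U$ of $W_F\times SL_2(\CC)$, the function $\gamma(s,U)$ is holomorphic at $s=0$, and it vanishes there exactly when $U$ has a nonzero fixed vector. So $\alpha\in\Delta'_\sigma$ if and only if $r_\alpha\circ\phi$ has a nonzero fixed vector. The Lie algebra of $C_\phi$ consists of the $\phi$-fixed vectors in that of $\widehat G$. The condition therefore says that $C_\phi^\circ$ has a root with respect to $A_{\widehat M}$ proportional to $\alpha^\vee$. Hence $W'_\sigma$ and $W^\circ_\phi$ are generated by the same reflections. If $W(\sigma)\subset W_\phi$, then $R_{\phi,\sigma}=W(\sigma)/W'_\sigma\simeq R_\sigma$.
\end{proof}

\subsection{Classical groups}
Let $G^*$ be $SO_{2n+1}$, $Sp_{2n}$, $SO_{2n}$ or $SO^*_{2n}$. Then
\[
M^*=\prod_jGL_{n_j}\times G^*_-,\qquad M(F)=\prod_jGL_{n_j/d}(D)\times G_-(F),
\]
where $G_-^*$ is of the same type as $G^*$, and $D$ is $F$ or the quaternion division algebra, of degree $d$. A split $SO_2$ is counted among the general linear factors. We write $\sigma=(\otimes_j\sigma_j)\otimes\tau$ and $\phi=(\oplus_j\phi_j)\oplus\phi_-$. As in \cite{CG}, the parameter $\phi_-$ is taken up to equivalence as a linear representation. This ambiguity does not affect $W_\phi$ or $W^\circ_\phi$. We use two known results.
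\begin{enumerate}[(C1)]
\item The set $\Pi_\disc(M^*)$ is partitioned into nonempty packets $\Pi_\phi(M^*)$, indexed by the elliptic tempered parameters, and $(\sigma,\phi)$ satisfies Langlands' formula for $\sigma\in\Pi_\phi(M^*)$ (\cite[Theorem 1.5.1, Proposition 2.3.1]{Art13}, \cite{Sha}).
\item Let $U$ be any quadratic space of even dimension, and let $c\in O(U)\setminus SO(U)$. Each discrete series $\tau$ of $SO(U)$ has a tempered parameter with two properties. Langlands' formula holds with it for all the Levi subgroups $GL_b\times SO(U)$. Moreover, ${}^c\tau\simeq\tau$ if and only if this parameter has an irreducible summand of odd dimension (\cite[\S4 and Appendix A]{CZ}; see \cite[Theorem 2.2.4]{Art13} for the quasi-split case).
\end{enumerate}
Both rest on Arthur's classification for quasi-split groups, as completed by \cite{MW16,AGIKMS,HD}. That classification is used only in this subsection.

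For an inner form $M$, let $\Pi_\phi(M)$ be the set of $\sigma\in\Pi_\disc(M)$ whose stable packet meets $\Pi_\phi(M^*)$.

\begin{thm}\label{thm:classical}
For every inner form $(G,M)$, the sets $\Pi_\phi(M)$ are nonempty and partition $\Pi_\disc(M)$. For $M=M^*$ they are the packets of \textup{(C1)}. If $\sigma^*\in\Pi_\phi(M^*)$ and $\sigma\in\Pi_\phi(M)$, then $R_{\sigma^*}=R_\sigma$ as subgroups of $W_M$, and
\[
R_{\sigma^*}\simeq R_{\phi,\sigma^*}=R_\phi=R_{\phi,\sigma}\simeq R_\sigma .
\]
\end{thm}

\begin{proof}
By Lemma \ref{lm:packets}(a), the sets are nonempty and cover $\Pi_\disc(M)$. We show that a stable packet meets only one $\Pi_\phi(M^*)$. The inner product defining linking is a product over the factors of $M$. On a general linear factor, linking is the Jacquet--Langlands correspondence, by \cite{DKV} and (E2). So the $\phi_j$ are determined by the stable packet.

To recover $\phi_-$ we vary an argument of Gan and Savin \cite[Lemma 12.3]{GS}. Let $\phi_0$ be an irreducible unitary representation of $W_F$ of dimension $b$. The discrete series of $GL_{2b}(F)$ with parameter $\phi_0\boxtimes\nu_2$ transfers to $GL_{2b/d}(D)$ for both values of $d$. Also, $GL_{2b/d}(D)\times G_-(F)$ is a Levi subgroup in an inner form of a larger classical group. Tensoring a chain of linked representations $\tau$ with these discrete series gives a linked chain for $GL_{2b}\times G_-^*$. By Theorem \ref{thm:main} and (C1), the stable packet therefore determines the zeros and poles of
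\[
g(s)=\gamma(s,(\phi_0\boxtimes\nu_2)\otimes\phi_-)\,\gamma(-s,(\phi^\vee_0\boxtimes\nu_2)\otimes\phi_-),
\]
since the remaining $\gamma$-factors in \eqref{eq:Langlands} do not involve $\phi_-$. On the real axis, $\gamma(s,\nu_a)$ has a simple zero at $(1-a)/2$ and a simple pole at $(1+a)/2$. Irreducible tempered representations which are nontrivial on $W_F$ contribute no real zeros or poles. Let $k_a$ be the multiplicity of $\phi_0^\vee\boxtimes\nu_a$ in $\phi_-$. From $\nu_2\otimes\nu_a=\nu_{a+1}\oplus\nu_{a-1}$ we obtain
\[
\sum_{s\in\mathbb R}\operatorname{ord}_s(g)\,X^{2s}=-(X^2-X^{-2})\sum_{a\ge1}k_a(X^a-X^{-a}).
\]
This determines every $k_a$. As $\phi_0$ is arbitrary, it determines $\phi_-$. The first two assertions follow. When $G_-=SO(U)$ with $\dim U$ even, the same computation shows that the parameter of $\tau$ in (C2) is $\phi_-$.

Now let $\sigma\in\Pi_\phi(M)$. By Theorem \ref{thm:main} and (C1), the pair $(\sigma,\phi)$ satisfies Langlands' formula. So $W'_\sigma=W_\phi^\circ$, and the proof of Lemma \ref{lm:criterion} shows that $\Delta'_\sigma$ depends only on $\phi$. It remains to prove that $W(\sigma)=W_\phi$.

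An element $w\in W_M$ is a signed permutation of the general linear blocks. A sign change replaces $\sigma_j$ and $\phi_j$ by their contragredients; for $D\neq F$ this follows from the Jacquet--Langlands character identity. So $w$ fixes $\otimes_j\sigma_j$ if and only if it fixes the tuple $(\phi_j)$. Call $w$ \emph{odd} if $G^*$ is even orthogonal and the sum of the $n_j$ over the blocks whose sign changes is odd. If $w$ is not odd, it has representatives acting trivially on $G_-$ and on $\widehat G_-$, and we are done. If $w$ is odd, then some $n_j$ is odd, so $D=F$ and $G_-=SO(U)$ with $U\ne0$. Here $w$ acts on $G_-$ and on $\widehat G_-$ through elements of determinant $-1$. Such an element fixes the $\widehat G_-$-class of $\phi_-$ exactly when $\phi_-$ has a summand of odd dimension. By (C2), this is exactly when ${}^c\tau\simeq\tau$.
\end{proof}

\begin{rem}
By Lemma \ref{lm:packets}(c), any classification for the inner forms which satisfies the stable character identities has the $\Pi_\phi(M)$ as its packets. So Theorem \ref{thm:classical} contains \cite[Theorem 3.6]{CG}. If $W_M$ has no odd element, the description of linking on the general linear factors already gives $W(\sigma)=W(\Pi)$, and so $R_\sigma=R_\Pi$ without (C1) or (C2). This covers types $B$ and $C$ and all the quaternionic groups.
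\end{rem}

\subsection{Levi subgroups of type $A$}
Let $G^*$ be any split group, and suppose that every simple factor of $M^*$ is of type $A$. We first recall the parameters, following \cite{HS}.

Assume that $G^*_\der$ is simply connected. Then $M^*_\der$ is a product of special linear groups, whose standard representations extend to $M^*$. These extensions and the map $M^*\to M^*/M^*_\der$ give an embedding
\[
\iota:M^*\to\widetilde M^*=\prod_jGL_{n_j},\qquad n_j\ge1,
\]
which identifies the derived groups. Its cokernel is a split torus $C$, and the dual map $\hat\iota$ is surjective with kernel $\widehat C$. Twisting gives an embedding $M\to\widetilde M$ for each inner form. Every $\sigma\in\Pi_\disc(M)$ occurs in the restriction of some $\tilde\sigma\in\Pi_\disc(\widetilde M)$, unique up to a character of $C(F)$. That restriction is a multiple of the sum of the $\widetilde M(F)$-conjugates of $\sigma$. The parameter of $\sigma$ is $\phi=\hat\iota\circ\tilde\phi$, where $\tilde\phi$ is the parameter of the Jacquet--Langlands transfer of $\tilde\sigma$.

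For general split $G^*$, pass to a central extension by a split torus whose derived group is simply connected. The parameter of the pullback of $\sigma$ takes values in $\widehat M$, by compatibility with central characters, and it is by definition the parameter of $\sigma$. This passage changes neither linking, nor Plancherel measures, nor any of the Weyl groups. So we keep the assumption on $G^*_\der$ in the proofs.

\begin{thm}\label{thm:typeA}
Let $G^*$ be split, let $M^*$ be of type $A$, and let $(G,M)$ be any inner form. Let $\sigma\in\Pi_\disc(M)$ have parameter $\phi$ and stable packet $\Pi$. Then $(\sigma,\phi)$ satisfies Langlands' formula, and
\[
R_\Pi\simeq R_\phi,\qquad R_\sigma\simeq R_{\phi,\sigma}.
\]
\end{thm}

For example, the theorem applies to every proper Levi subgroup of the non-split inner forms of split $E_6$, and to the Levi subgroups of types $A_7$ and $A_4\times A_2\times A_1$ in $E_8$.

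\begin{lm}\label{lm:typeA}
The stable packets are the fibres of $\sigma\mapsto\phi$, and this map is $W_M$-equivariant. Consequently $W(\Pi)=W_\phi$.
\end{lm}

\begin{proof}
Regular elements of $M(F)$ are stably conjugate if and only if they are $\widetilde M(F)$-conjugate. So $\theta^\st_\sigma$ is the average of the $\theta_{\sigma'}$ over the $\widetilde M(F)$-conjugates $\sigma'$ of $\sigma$, and is a positive multiple of the restriction of $\overline\Theta_{\tilde\sigma}$. Two parameters $\tilde\phi$ have the same image under $\hat\iota$ exactly when they differ by a character of $C(F)$. By the character identity of \cite{DKV}, the line $\CC\theta_\sigma^\st$ thus depends only on $\phi$. By (E2) on $M^*$, these lines are nonzero and mutually orthogonal. This proves the first assertion.

Let $w\in W_M$. Composing the extension of a standard representation with $\operatorname{Ad}(w)$ gives another such extension or its dual, twisted by a character of $M^*/M^*_\der$. So $\operatorname{Ad}(w)$ extends to an automorphism of $\widetilde M^*$. This automorphism is composed of inner automorphisms, permutations of factors, inverse transposes, central twists, and automorphisms of $M^*/M^*_\der$. The local Langlands correspondence for general linear groups commutes with each of these.
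\end{proof}

The next proof compares two global functional equations, as in \cite{Hen10}. We use Galois representations of regular weight in place of Artin representations, which lets us reach every supercuspidal representation.

\begin{pro}\label{pro:typeA}
Let $M$ be a maximal Levi subgroup of a split group $G$. Let $\iota:M\to\widetilde M=\prod_jGL_{n_j}$ be an embedding which identifies the derived groups. Let $\tilde\pi=\otimes_j\tilde\pi_j$ be a supercuspidal representation of $\widetilde M(F)$ with parameter $\tilde\phi$, and let $\pi$ be a constituent of its restriction to $M(F)$. Then $(\pi,\hat\iota\circ\tilde\phi)$ satisfies Langlands' formula.
\end{pro}

\begin{proof}
There is one root $\alpha$. Let $r_1,\dots,r_e$ be the irreducible summands of $r_\alpha\circ\hat\iota$. Their weights are distinct coroots of $G$, so they have multiplicity one. Choose $\xi\in X^*(\widetilde M)$ whose restriction to $M$ is not in $X^*(G)\otimes\QQ$. Let $Q(s)$ be the quotient \eqref{eq:Langlands} at $\lambda=s\xi$. Characters of $G$ do not affect \eqref{eq:Langlands}, so we must show that $Q$ has no zeros or poles. An unramified twist of $\tilde\pi$ only translates $Q$. The choice of $\pi$ does not matter: for unitary $\tilde\pi$ the constituents are linked, as in the proof of Lemma \ref{lm:typeA}.

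\emph{Step 1: globalization.} Take a totally real field $k^+$ of even degree with a completion equal to $F$. Let $k$ be its compositum with an imaginary quadratic field in which $p$ splits, and let $c$ be complex conjugation. There are two places $v$ and $\bar v=cv$ of $k$ above the given place of $k^+$.

For each $j$ there is a unitary group in $n_j$ variables for $k/k^+$ which is compact at infinity and quasi-split at the finite places. A Poincar\'e series with small support at an auxiliary place produces an automorphic representation of it with any prescribed component at infinity, and with an unramified twist of $\tilde\pi_j$ at $v$. Its base change $\dot\pi_j$ to $GL_{n_j}(\A_k)$ exists, is regular algebraic and conjugate self-dual, and has the same component at $v$ \cite[Corollaire 5.3]{Lab}. That component is supercuspidal, so $\dot\pi_j$ is cuspidal. We may assume $\dot\pi_{j,v}=\tilde\pi_j$. We choose the components at infinity so that, at each infinite place, the weights of each $r_l$ take distinct values on the infinitesimal character. This excludes only finitely many hyperplanes.

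Regard $G$, $M$ and $\iota$ as split objects over $k$. Restricting the cusp forms of $\otimes_j\dot\pi_j$ gives a cuspidal representation $\dot\pi$ of $M(\A_k)$, whose local components are constituents of the local restrictions \cite{LS}.

\emph{Step 2: the Galois functional equation.} By \cite[Theorem 2.1.1]{BLGGT}, the representation $\dot\pi_j$ has a pure, totally odd, polarized compatible system $\varrho_j$ of $\ell$-adic representations. At each finite place it corresponds to $\dot\pi_j|\det|^{(1-n_j)/2}$. Total oddness means that the polarization is symmetric. So, in a suitable basis,
\[
\varrho_j(cgc)=\varepsilon(g)^{1-n_j}\,{}^t\varrho_j(g)^{-1},
\]
where $\varepsilon$ is the cyclotomic character and $c$ now denotes any complex conjugation in the Galois group of $k^+$.

Put $\mathcal R_l=r_l\circ(\varrho_j)_j$. This is a pure weakly compatible system, and it is regular by our choice at infinity. The contravariant form on $r_l$ is symmetric, so $r_l({}^tg)={}^tr_l(g)$ in a suitable basis. Hence $\mathcal R_l(cgc)=\varepsilon(g)^{a}\,{}^t\mathcal R_l(g)^{-1}$ for some integer $a$. Thus $\mathcal R_l$ is totally odd and polarized, with multiplier $\varepsilon^a\delta_{k/k^+}^{a+1}$, where $\delta_{k/k^+}$ is the quadratic character.

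Patrikis and Taylor \cite[Corollary 2.2]{PT} prove that a pure, regular, totally odd, polarized weakly compatible system over a CM field is strictly compatible, and that its $L$-function is meromorphic and satisfies the expected functional equation. This applies to each $\mathcal R_l$. We undo the half-integral shifts, so that its local factors at the finite places are those of $r_l$ composed with the parameters of $\otimes_j\dot\pi_j$.

\emph{Step 3: comparison.} Let $\Sigma$ be a finite set of places containing those above $p$ and $\infty$, outside which all data are unramified. Twisting by $|\xi|^s$ twists $r_l$ by $|\cdot|^{a_ls}$ for a nonzero integer $a_l$. The functional equation of the global intertwining operators and the Gindikin--Karpelevich formula give, up to a constant,
\[
\prod_{x\in\Sigma}\mu(\dot\pi_{x,s\xi})=\prod_l\frac{L^\Sigma(a_ls,\mathcal R_l)\,L^\Sigma(-a_ls,\mathcal R_l^\vee)}{L^\Sigma(1-a_ls,\mathcal R^\vee_l)\,L^\Sigma(1+a_ls,\mathcal R_l)} .
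\]
By Step 2, the right side is $\prod_{x\in\Sigma}\prod_l\gamma_x(a_ls,\mathcal R_l)\gamma_x(-a_ls,\mathcal R_l^\vee)$. Let $Q_x(s)$ be $\mu(\dot\pi_{x,s\xi})$ divided by the $\gamma$-factors at $x$. Then $\prod_{x\in\Sigma}Q_x$ is constant, and $Q_v$ has the same zeros and poles as $Q$.

If $x$ has residue characteristic $p'$, then $Q_x$ is a rational function of $p'^{-s}$. If $x$ is infinite, then $Q_x$ is built from exponentials and $\Gamma$-functions, and its zeros and poles lie in a horizontal strip. A zero or pole of $\prod_{x\mid p}Q_x$ would recur along a whole coset of $(2\pi i/\log p)\mathbb Z$. Since $\log p/\log p'$ is irrational for $p'\ne p$, that coset contains only finitely many zeros and poles of the other $Q_x$. So $\prod_{x\mid p}Q_x$ has no zeros or poles.

\emph{Step 4: isolating $v$.} Let $t\in(2\pi/\log p)\QQ$. Choose a Hecke character $\eta_0$ of finite order which is $|\cdot|^{it}$ at $v$ and trivial at the other places above $p$. Put $\eta=\eta_0/(\eta_0\circ c)$. Twisting $\otimes_j\dot\pi_j$ and $\dot\pi$ by $\eta\circ\xi$ preserves conjugate self-duality and the components at infinity. Steps 2 and 3 then show that
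\[
Q_v(s+it)\,Q_{\bar v}(s-it)\prod_{x\mid p,\ x\ne v,\bar v}Q_x(s)
\]
has no zeros or poles. Suppose that $s_0$ is a zero or pole of $Q_v$. Then for every such $t$, either $Q_{\bar v}$ has a zero or pole at $s_0-2it$, or one of the remaining $Q_x$ has one at $s_0-it$. This confines $t$ to a discrete subset of $\mathbb R$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:typeA}]
By Lemma \ref{lm:typeA} and Theorem \ref{thm:main}, it suffices to prove Langlands' formula when $M=M^*$. Let $(\widetilde M_0,\tilde\rho)$ be the cuspidal support of $\tilde\sigma$, and put $M_0=M\cap\widetilde M_0$. Then $\sigma$ is a subquotient of $i_{M,M_0}(\rho)$ for a constituent $\rho$ of the restriction of $\tilde\rho$. By (P2), we have $\mu_\alpha(\sigma_\lambda)=\prod_\beta\mu_\beta(\rho_\lambda)$, where $\beta$ runs over the reduced roots of $A_{M_0}$ in $N\cap M_\alpha$. The restriction of $r_\alpha$ to $\widehat M_0$ is the sum of the same $r_\beta$. A $\gamma$-factor depends only on the semisimplified Weil--Deligne representation, so the denominator of \eqref{eq:Langlands} factors in the same way. Proposition \ref{pro:typeA}, applied to each $\beta$, now gives Langlands' formula.

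Lemmas \ref{lm:criterion} and \ref{lm:typeA} give $W'_\Pi=W^\circ_\phi$ and $W(\sigma)\subset W(\Pi)=W_\phi$. Both isomorphisms follow.
\end{proof}

\appendix
\section{Global inner forms and a simple trace formula}\label{sec:app}

The arguments here are standard ones of Langlands and Kottwitz, in the simple form that we need. Let $k$ be totally imaginary, with Galois group $\Gamma$ and decomposition groups $\Gamma_x$. For a connected reductive $k$-group $H$, one has $H^1(k_x,H)=\pi_1(H)_{\Gamma_x,\mathrm{tors}}$ at the finite places, and the sequence
\begin{equation}\label{eq:Kot}
H^1(k,H)\longrightarrow\bigoplus_xH^1(k_x,H)\longrightarrow\pi_1(H)_{\Gamma,\mathrm{tors}}
\end{equation}
is exact \cite[1.2, 2.6]{Kot86}. If $H$ is semisimple and simply connected, then $H^1(k,H)=1$ \cite[Ch.~6]{PR}.

\begin{proof}[Proof of Lemma \ref{lm:global}]
Let $E/F$ be the splitting field of $G^*$. By Krasner's lemma there are a Galois extension $E_0/k_0$ of number fields and a place $v_0$ of $k_0$ with $k_{0,v_0}=F$ and $E_0\otimes_{k_0}F=E$. Let $k$ be the compositum of $k_0$ with enough imaginary quadratic fields in which $p$ splits, so that at least $h+4$ places lie above $v_0$. At each of them the completion is $F$, and the decomposition group is all of $\Gal(kE_0/k)=\Gal(E/F)$. Choose $V_0,v_1,v_2,v_3$ and one more place $v_4$ among them. The based root data of $G^*$ and $M^*$, with their Galois action, define $(\dot G^*,\dot M^*)$. This gives (a).

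For $H=\dot M^*/Z(\dot G^*)$, the last group in \eqref{eq:Kot} is $H^1(F,\bar M)$, of order $h$. A family which has the same class at the $h$ places of $V_0$, and is trivial elsewhere, has sum zero. So it is global. This gives (b).

By the open Bruhat cell, it suffices to prove (c) for a maximal torus $T_0$ of a Borel subgroup of $\dot M^*$. Choose an exact sequence $1\to T_1\to T_2\to T_0\to1$ of tori split by $kE_0$, where $T_2$ is a power of $\operatorname{Res}_{kE_0/k}\mathbb G_m$. The torus $T_2$ has weak approximation and trivial $H^1$. So it is enough that $H^1(k,T_1)$ map onto the product of the $H^1(k_x,T_1)$ over our $h+3$ places. This follows from \eqref{eq:Kot}, because $H^1(k_{v_4},T_1)$ maps isomorphically onto the last group there.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lm:trace}]
The function $f_{v_2}$ is a supercusp form, and $f_y$ is supported on the elliptic set. The simple trace formula of Deligne and Kazhdan (\cite{DKV}, \cite[4.9]{Hen84}) therefore gives
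\[
I_i(f)=\sum_\delta\operatorname{vol}\bigl(T(k)\dot A(\A)\backslash T(\A)\bigr)\int_{T(\A)\backslash\dot M_i(\A)}f(g^{-1}\delta g)\,dg .
\]
Here $\delta$ runs over the regular conjugacy classes of $\dot M_i(k)$, modulo $\dot A(k)$, which are elliptic at $y$, and $T$ is the centralizer of $\delta$. Only classes which are also elliptic at $V_0$ contribute. Only finitely many stable classes contribute, since the rational points of the variety of semisimple classes of $\dot M_i/\dot A$ are discrete and closed in its adelic points.

We first show that the stable classes elliptic at $V_0\cup\{y\}$ are the same for $\dot M^*$, $\dot M_1$ and $\dot M_2$. Let $H$ and $H'$ be two of these groups. Then $H'$ is the twist of $H$ by a class $z\in H^1(k,H_\ad)$ which is trivial outside $V_0$. Let $T\subset H$ be a maximal torus elliptic at $V_0\cup\{y\}$, and let $Z$ be the centre of $H_\scn$. The image of $\partial z\in H^2(k,Z)$ in $H^2(k,T_\scn)$ is locally trivial, because $H^2$ vanishes for an anisotropic torus over a $p$-adic field. It is therefore trivial, because the Hasse principle for $H^2$ holds for a torus which is anisotropic at one place \cite[Proposition 6.12]{PR}. So $\partial z=\partial z'$ for some $z'\in H^1(k,T_\ad)$. The map $\partial$ is injective on $H^1(k,H_\ad)$, since $H^1$ vanishes for all inner forms of $H_\scn$. Hence $z$ is represented by a cocycle in $T_\ad$, and $T$ transfers to $H'$.

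Now fix one such stable class $\gamma$, with torus $T$. For $K=k$ or $k_x$, the conjugacy classes of $\dot M_i(K)$ in $\gamma$ are parametrized by the group $\fD(K,T)$ of \eqref{eq:D}, compatibly with localization. Since $T_\scn$ is anisotropic at $y$, the group $H^1(k_y,T_\scn)=X_*(T_\scn)_{\Gamma_y}$ maps onto $X_*(T_\scn)_\Gamma$. By \eqref{eq:Kot} for $T_\scn$, the homomorphism
\[
\fD(k,T)\longrightarrow\bigoplus_{x\ne y}\fD(k_x,T)
\]
is therefore surjective. Its kernel is finite, since $H^1(k_y,T)$ and the group of locally trivial classes in $H^1(k,T)$ are finite. The order $\kappa$ of the kernel depends only on the map $T_\scn\to T$, and so not on $i$.

The orbital integrals of $f_y$ are constant on $\gamma$. So the adelic orbital integrals of $f$ at the rational classes in $\gamma$ have sum
\[
\kappa\,|\fD(k_y,T)|^{-1}\prod_xS_\gamma(f_x),
\]
where almost all factors equal $1$ \cite[\S7]{Kot86}. The lemma follows, with
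\[
c_y(\gamma)=\kappa\,|\fD(k_y,T)|^{-1}\operatorname{vol}\bigl(T(k)\dot A(\A)\backslash T(\A)\bigr).\qedhere
\]
\end{proof}

\begin{thebibliography}{AGIKMS24}

\bibitem[Art89]{Art89} J. Arthur, \emph{Unipotent automorphic representations: conjectures}, Ast\'erisque \textbf{171--172} (1989), 13--71.

\bibitem[Art93]{Art93} J. Arthur, \emph{On elliptic tempered characters}, Acta Math. \textbf{171} (1993), 73--138.

\bibitem[Art96]{Art96} J. Arthur, \emph{On local character relations}, Selecta Math. \textbf{2} (1996), 501--579.

\bibitem[Art13]{Art13} J. Arthur, \emph{The endoscopic classification of representations: orthogonal and symplectic groups}, Amer. Math. Soc. Colloq. Publ. \textbf{61}, 2013.

\bibitem[AT68]{AT} E. Artin and J. Tate, \emph{Class field theory}, Benjamin, 1968.

\bibitem[AGIKMS24]{AGIKMS} H. Atobe, W. T. Gan, A. Ichino, T. Kaletha, A. M\'inguez and S. W. Shin, \emph{Local intertwining relations and co-tempered $A$-parameters of classical groups}, arXiv:2410.13504.

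\bibitem[BLGGT14]{BLGGT} T. Barnet-Lamb, T. Gee, D. Geraghty and R. Taylor, \emph{Potential automorphy and change of weight}, Ann. of Math. \textbf{179} (2014), 501--609.

\bibitem[BP16]{BP} R. Beuzart-Plessis, \emph{A short proof of the existence of supercuspidal representations for all reductive $p$-adic groups}, Pacific J. Math. \textbf{282} (2016), 27--34.

\bibitem[CL14]{CL} K. F. Chao and W.-W. Li, \emph{Dual $R$-groups of the inner forms of $SL(N)$}, Pacific J. Math. \textbf{267} (2014), 35--90.

\bibitem[CZ21]{CZ} R. Chen and J. Zou, \emph{Local Langlands correspondence for even orthogonal groups via theta lifts}, Selecta Math. \textbf{27} (2021); arXiv:2008.02632.

\bibitem[Cho14]{Cho} K. Choiy, \emph{Transfer of Plancherel measures for unitary supercuspidal representations between $p$-adic inner forms}, Canad. J. Math. \textbf{66} (2014), 566--595.

\bibitem[CG16]{CG} K. Choiy and D. Goldberg, \emph{Invariance of $R$-groups between $p$-adic inner forms of quasi-split classical groups}, Trans. Amer. Math. Soc. \textbf{368} (2016), 1387--1410. Numbering follows the 2013 preprint.

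\bibitem[DKV84]{DKV} P. Deligne, D. Kazhdan and M.-F. Vign\'eras, \emph{Repr\'esentations des alg\`ebres centrales simples $p$-adiques}, in Repr\'esentations des groupes r\'eductifs sur un corps local, Hermann, 1984, 33--117.

\bibitem[DS26]{DS} T. Deng and D. She, \emph{Stability of the exterior cube $\gamma$-factors for $GL(6)$}, arXiv:2606.28091.

\bibitem[GS12]{GS} W. T. Gan and G. Savin, \emph{Representations of metaplectic groups I: epsilon dichotomy and local Langlands correspondence}, Compos. Math. \textbf{148} (2012), 1655--1694.

\bibitem[HD26]{HD} C. Halleck-Dub\'e, \emph{The weighted fundamental lemma for non-split groups}, arXiv:2611.26750.

\bibitem[HSX26]{HSX} D. Helm, M. Solleveld and Y. Xu, \emph{A generic categorical local Langlands correspondence for quasi-split reductive groups}, arXiv:2606.10149.

\bibitem[Hen84]{Hen84} G. Henniart, \emph{La conjecture de Langlands locale pour $GL(3)$}, M\'em. Soc. Math. France \textbf{11--12} (1984).

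\bibitem[Hen10]{Hen10} G. Henniart, \emph{Correspondance de Langlands et fonctions $L$ des carr\'es ext\'erieur et sym\'etrique}, Int. Math. Res. Not. (2010), 633--673.

\bibitem[HS12]{HS} K. Hiraga and H. Saito, \emph{On $L$-packets for inner forms of $SL_n$}, Mem. Amer. Math. Soc. \textbf{215} (2012).

\bibitem[Ish24]{Ish} H. Ishimoto, \emph{The endoscopic classification of representations of non-quasi-split odd special orthogonal groups for generic parameters}, Int. Math. Res. Not. (2024).

\bibitem[Kaz86]{Kaz} D. Kazhdan, \emph{Cuspidal geometry of $p$-adic groups}, J. Analyse Math. \textbf{47} (1986), 1--36.

\bibitem[Kot86]{Kot86} R. Kottwitz, \emph{Stable trace formula: elliptic singular terms}, Math. Ann. \textbf{275} (1986), 365--399.

\bibitem[Kot88]{Kot88} R. Kottwitz, \emph{Tamagawa numbers}, Ann. of Math. \textbf{127} (1988), 629--646.

\bibitem[Lab11]{Lab} J.-P. Labesse, \emph{Changement de base CM et s\'eries discr\`etes}, in On the stabilization of the trace formula, International Press, 2011, 429--470.

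\bibitem[LL79]{LL} J.-P. Labesse and R. P. Langlands, \emph{$L$-indistinguishability for $SL(2)$}, Canad. J. Math. \textbf{31} (1979), 726--785.

\bibitem[LS19]{LS} J.-P. Labesse and J. Schwermer, \emph{Central morphisms and cuspidal automorphic representations}, J. Number Theory \textbf{205} (2019), 170--193.

\bibitem[M{\oe}14]{Moe} C. M{\oe}glin, \emph{Paquets stables des s\'eries discr\`etes accessibles par endoscopie tordue; leur param\`etre de Langlands}, Contemp. Math. \textbf{614} (2014), 295--336.

\bibitem[MW95]{MW95} C. M{\oe}glin and J.-L. Waldspurger, \emph{Spectral decomposition and Eisenstein series}, Cambridge Univ. Press, 1995.

\bibitem[MW16]{MW16} C. M{\oe}glin and J.-L. Waldspurger, \emph{Stabilisation de la formule des traces tordue}, Progr. Math. \textbf{316--317}, Birkh\"auser, 2016.

\bibitem[MS00]{MS} G. Mui\'c and G. Savin, \emph{Complementary series for Hermitian quaternionic groups}, Canad. Math. Bull. \textbf{43} (2000), 90--99.

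\bibitem[PT15]{PT} S. Patrikis and R. Taylor, \emph{Automorphy and irreducibility of some $l$-adic representations}, Compos. Math. \textbf{151} (2015), 207--229.

\bibitem[PR94]{PR} V. Platonov and A. Rapinchuk, \emph{Algebraic groups and number theory}, Academic Press, 1994.

\bibitem[Rog81]{Rog} J. Rogawski, \emph{An application of the building to orbital integrals}, Compos. Math. \textbf{42} (1981), 417--423.

\bibitem[Sha90]{Sha} F. Shahidi, \emph{A proof of Langlands' conjecture on Plancherel measures; complementary series for $p$-adic groups}, Ann. of Math. \textbf{132} (1990), 273--330.

\bibitem[Sil78]{Sil} A. Silberger, \emph{The Knapp--Stein dimension theorem for $p$-adic groups}, Proc. Amer. Math. Soc. \textbf{68} (1978), 243--246; correction, \textbf{76} (1979), 169--170.

\bibitem[Var24]{Var} S. Varma, \emph{Some comments on the stable Bernstein center}, preprint, 2024.

\bibitem[Wal03]{Wal} J.-L. Waldspurger, \emph{La formule de Plancherel pour les groupes $p$-adiques (d'apr\`es Harish-Chandra)}, J. Inst. Math. Jussieu \textbf{2} (2003), 235--333.

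\end{thebibliography}
\end{document}
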